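\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RN}{\mathbb{R}^N}
\newcommand{\Lc}{\mathscr{L}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\title[Analyticity of the blow-up set]{Analyticity of the blow-up set in every codimension for the semilinear heat equation with an arbitrary power}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $u$ be a solution of $\partial_tu=\Delta u+|u|^{p-1}u$ in $\RN$ which blows up in finite time on a set $S$. The exponent $p>1$ is arbitrary, and no sign condition or bound on the blow-up rate is assumed. Suppose that at one point $\hat a$ the solution has the logarithmic profile in $\ell$ directions. We show that if $S$ contains a topological disc of dimension $N-\ell$ centered at $\hat a$, then $S$ is a real-analytic manifold near $\hat a$. Ghoul, Nguyen and Zaag obtained $\mathcal C^2$ regularity for Sobolev subcritical $p$. We also prove analyticity, in every codimension, along discs of degenerate blow-up points whose profile is positive in the transverse directions. The proof rests on a linear estimate which controls both a perturbation of the solution and the displacement of its blow-up set, with no loss of derivatives or logarithms.
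\end{abstract}

\maketitle

\section{Introduction.}

This paper deals with the Cauchy problem
\begin{equation}\label{eq:u}
\partial_tu=\Delta u+|u|^{p-1}u,\qquad u(0)=u_0\in L^\infty(\RN),
\end{equation}
where $u$ is real valued and $p>1$. We assume that the maximal existence time $T$ is finite. The blow-up set $S$ consists of the points $a$ such that $u$ is unbounded in every neighborhood of $(a,T)$. Throughout,
$$\tau=T-t,\qquad s=-\log\tau,\qquad \kappa=(p-1)^{-\frac1{p-1}},\qquad q=\frac p{p-1}.$$

We say that $u$ has a \emph{profile of order $m$} at $a$ if, for one choice of the sign,
\begin{equation}\label{eq:profile}
\pm\,\tau^{\frac1{p-1}}u\big(a+R_m(\tau)x,t\big)\to\kappa\big(1+P_a(x)\big)^{-\frac1{p-1}}\quad\text{as }t\to T,
\end{equation}
locally uniformly in $x$, in one of the following two cases.

\smallskip
\noindent -- \emph{Case 1 (nondegenerate).} Here $m=2$, $R_2(\tau)=\sqrt{\tau|\log\tau|}$ and $P_a(x)=|\pi_ax|^2/(4q)$, where $\pi_a$ is an orthogonal projection of rank $\ell_a\ge1$.

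\smallskip
\noindent -- \emph{Case 2 (degenerate).} Here $m\ge4$ is even, $R_m(\tau)=\tau^{1/m}$, and $P_a\ge0$ is a nonzero homogeneous polynomial of degree $m$.

\smallskip
\noindent We write $S_m$ for the set of such points, and
$$L_a=\{e\in\RN:\ \partial_eP_a\equiv0\}.$$
In Case 1, $L_a=\ker\pi_a$. When $(N-2)p<N+2$ and $u$ is not constant in space, every blow-up point has a profile; see Vel\'azquez \cite{V92}, together with \cite{FK92,MZ00,GMS04}.

In this subcritical range, the study of the geometry of $S$ began with Vel\'azquez \cite{V93}, who bounded its dimension by $N-1$. Zaag \cite{Z02a} proved that, near a point of Case 1 with $\ell_a=\ell$, a blow-up set which contains a suitable continuum of dimension $N-\ell$ is a $\mathcal C^1$ manifold. For $\ell=1$ he improved this to $\mathcal C^{1,\alpha}$ in \cite{Z02b} and to $\mathcal C^2$ in \cite{Z06}. The work closest to ours is that of Ghoul, Nguyen and Zaag \cite{GNZ17}, who reached $\mathcal C^2$ for all $\ell$. In Case 2, Merle and Zaag \cite{MZ21} found constraints on the way blow-up points may accumulate in the plane.

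Our main result replaces $\mathcal C^2$ by real-analytic and removes the restriction on $p$. A \emph{$d$-disc centered at $\hat a$} is the image of a continuous injective map from the open unit ball of $\R^d$ to $\RN$ which sends $0$ to $\hat a$.

\begin{theorem}[Analyticity near a nondegenerate point]\label{th:1}
Let $p>1$ and $1\le\ell\le N-1$. Assume that $u$ satisfies \eqref{eq:profile} at $\hat a$, in Case 1 with $\ell_{\hat a}=\ell$.
\begin{itemize}
\item[(i)] Near $\hat a$, the set $S$ lies in a $\mathcal C^\infty$ submanifold of dimension $N-\ell$, whose tangent space at $\hat a$ is $L_{\hat a}$.
\item[(ii)] If $S$ contains an $(N-\ell)$-disc centered at $\hat a$, then $S$ is a real-analytic submanifold of dimension $N-\ell$ near $\hat a$.
\end{itemize}
\end{theorem}

\begin{remark}
Part (ii) applies when $S$ is locally a $\mathcal C^1$ manifold of dimension $N-\ell$, as in the main theorem of \cite{GNZ17}. The second version of that theorem assumes, among other things, that the projection of $S\cap B(\hat a,\delta)$ on $\hat a+L_{\hat a}$ is a neighborhood of $\hat a$ for every $\delta>0$. By (i), this condition alone provides the disc.
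\end{remark}

The method also covers degenerate profiles.

\begin{theorem}[Analyticity near a degenerate point]\label{th:2}
Let $p>1$, $m\ge4$, $\hat a\in S_m$ and $d=\dim L_{\hat a}$.
\begin{itemize}
\item[(i)] Near $\hat a$, the set $S_m$ lies in a $\mathcal C^\infty$ submanifold of dimension $d$, whose tangent space at $\hat a$ is $L_{\hat a}$.
\item[(ii)] If $d\ge1$, $P_{\hat a}>0$ outside $L_{\hat a}$, and $S_m$ contains a $d$-disc centered at $\hat a$, then near $\hat a$ the set $S$ equals $S_m$ and is a real-analytic submanifold of dimension $d$.
\end{itemize}
\end{theorem}

\begin{remark}
We do not know whether the manifolds in part (i) of these theorems can always be chosen analytic. Nor do we prove analyticity when the profile polynomial vanishes in some direction normal to $S$.
\end{remark}

Similar questions arise in geometry. For mean curvature flow, Sun, Wang and Xue \cite{SWX25} placed the degenerate cylindrical singularities in $\mathcal C^{2,\alpha}$ submanifolds, and Fang, Han and Wang \cite{FHW26} proved that nonisolated necks of mean convex flows form analytic curves. Halavati and Spolaor \cite{HS26} used Cauchy majorants to prove the analyticity of certain singular strata of minimal submanifolds.

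We now describe the proof. In \cite{Z06,GNZ17}, regularity is read from the first terms of an expansion around a non-explicit profile. We use three other arguments.
\begin{itemize}
\item[-] The unknown $v=u^{1-p}/(p-1)$ solves an equation with a concave nonlinearity. This gives a short Liouville theorem, valid for all $p$, from which ODE behavior spreads from $\hat a$ to a neighborhood. The use of a Liouville theorem for this purpose is due to Merle and Zaag \cite{MZ00}.
\item[-] In similarity variables, a solution which stays bounded lies on a center-stable manifold. This yields $N+1$ smooth equations satisfied by all nearby blow-up points. The center manifold point of view goes back to Filippas and Kohn \cite{FK92}. We use weighted supremum norms, as do Bricmont and Kupiainen \cite{BK94}.
\item[-] We slide the solution along $S$ and show that the result is analytic in the sliding parameter. This is the parameter trick of Angenent \cite{A90}, localized as in \cite{EPS03}. It needs a linear estimate without loss, which we prove by rescaling, in the manner of Simon \cite{S97}. In Case 1 the estimate is critical, and it holds because of the damping term $-2A/s$ in the equation of the neutral mode $A$. The same term produces the rate $s^{-2}$ in \cite{Z02b,GNZ17}.
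\end{itemize}

Section \ref{sec:2} states the intermediate results and deduces both theorems from them. Their proofs are in Section \ref{sec:3}.

\section{Formulation of the problem and main steps of the proof of analyticity.}\label{sec:2}

There are four parts. Part 1 localizes the problem, and Part 2 produces smooth equations for $S$. Part 3 gives smooth regularity and the behavior of $u$ along $S$. Part 4 gives analyticity. We assume that \eqref{eq:profile} holds at $\hat a$ with the sign $+$. In particular,
\begin{equation}\label{eq:kappa}
\tau^{\frac1{p-1}}u(\hat a+\sqrt\tau\,y,t)\to\kappa\quad\text{locally uniformly in }y.
\end{equation}
We often use $\tau$ as the time variable, so that $\partial_t=-\partial_\tau$. The symbols $\nabla$ and $\Delta$ act on space variables only.

\subsection{Part 1: ODE behavior in a neighborhood of $\hat a$.}
Where $u>0$, the function $v=u^{1-p}/(p-1)$ solves
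\begin{equation}\label{eq:v}
\partial_tv=\Delta v-q\frac{|\nabla v|^2}v-1.
\end{equation}
Set $\Q=|\nabla^2v|+|\nabla v|^2/v$ and $\eps_0=1/(2N+2q)$. The quantity $\Q$ is scale invariant, and $\Q\le\eps_0$ implies $|\partial_tv+1|\le\frac12$.

\begin{proposition}[Local ODE behavior]\label{pr:ode}
There are $\delta_0>0$ and $t_0<T$ such that, in $B(\hat a,4\delta_0)\times[t_0,T)$, we have $u\ge1$ and $\Q\le\eps_0$, and $\Q\to0$ uniformly as $v\to0$.
\end{proposition}

Hence $v$ has a continuous limit $v^*$ at time $T$. Put $U=v-\tau$. In this ball,
\begin{equation}\label{eq:vstar}
|U-v^*|\le\tau/2,\qquad S=\{v^*=0\},\qquad \sqrt\tau\,|\nabla v|\le\eps(s)\,v,
\end{equation}
where $\eps(s)\to0$. The last bound holds because $\tau|\nabla v|^2/v^2\le\Q\tau/v$. We take $\eps$ continuous and nonincreasing, with $\eps(s)\ge1/s$. Define
$$\omega_2(\varrho)=\varrho^2/|\log\varrho^2|,\qquad\omega_n(\varrho)=\varrho^n\quad(n\ge3).$$
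Since $U=v^*+o(\tau)$ as $v\to0$, and $\omega_m(R_m(\tau))\sim\tau$, at each point $a\in S_m$ of the ball we have
\begin{equation}\label{eq:final}
v^*(a+\varrho x)/\omega_m(\varrho)\to P_a(x)\quad\text{locally uniformly as }\varrho\to0.
\end{equation}

\subsection{Part 2: Smooth equations for the blow-up set.}
Fix $\chi_0\in\mathcal C^\infty_c(B(\hat a,3\delta_0);[0,1])$, equal to $1$ on $B(\hat a,2\delta_0)$. From now on, base points $a$ satisfy $|a-\hat a|\le\delta_0$. For $s\ge s_0$, with $s_0$ large, let
$$Z_a(y,s)=\tau^{-1}(\chi_0U)(a+\sqrt\tau\,y,\tau),\qquad \Lc=\Delta-\tfrac12y\cdot\nabla+1.$$
Let $\rho=(4\pi)^{-N/2}e^{-|y|^2/4}$ and $\langle g\rangle=\int g\rho\,dy$. Denote by $\Pi_j$ the orthogonal projection of $L^2_\rho$ on polynomials of degree at most $j$, and put $\Pi=\Pi_1$. Hermite polynomials of degree $j$ are eigenfunctions of $\Lc$ with eigenvalue $1-j/2$. For $k>0$, set
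$$\|g\|_k=\sup_ye^{-k|y|}|g(y)|,\qquad\|g\|_k'=\|g\|_k+\|\nabla g\|_k.$$
Let $\E$ be the Fr\'echet algebra of continuous functions $g$ on $\RN\times[s_0,\infty)$ such that $\sup_se^{-\eta s}\|g(s)\|_\eta<\infty$ for every $\eta>0$. Let $\E^1=\{g:\ g,\nabla g\in\E\}$.

\begin{proposition}[Projection on a center-stable manifold]\label{pr:cs}
There is a $\mathcal C^\infty$ map $a\mapsto\hat Z_a\in\E^1$ such that $\lambda(a)=Z_a(s_0)-\hat Z_a(s_0)$ is an affine function of $y$, and the following holds.
\begin{itemize}
\item[(i)] $\lambda=0$ on $S$.
\item[(ii)] Let $n\ge0$, and suppose that the derivatives of $\lambda$ of order less than $n$ vanish at $a$. Let $\mathsf D$ be a homogeneous differential operator of order $n$ with constant coefficients. Then
\begin{equation}\label{eq:phi}
\phi=\mathsf D_a(Z_a-\hat Z_a)=e^{ns/2}\,\mathsf D_yZ_a-\mathsf D_a\hat Z_a
\end{equation}
solves $\partial_s\phi=\Lc\phi+b\cdot\nabla\phi+c\phi$ with $|b|+|c|\le C\eps(s)$. It vanishes if $\phi(s_0)=\mathsf D\lambda(a)$ does, and
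\begin{equation}\label{eq:cone}
\|\phi(\sigma)\|_1'\le Ce^{-\frac38(s-\sigma)}|\Pi\phi(s)|\qquad(s_0\le\sigma\le s).
\end{equation}
The constants do not depend on $a$ or $\mathsf D$.
\end{itemize}
\end{proposition}

\subsection{Part 3: Smooth regularity and uniform behavior along the blow-up set.}
The profile determines which derivatives of $\lambda$ are nondegenerate. Let $F_m=(\partial^\beta\lambda)_{|\beta|=m-2}$.

\begin{proposition}[A constraint at points of order $m$]\label{pr:constraint}
If $a\in S_m$, then $F_m(a)=0$ and $\ker dF_m(a)\subset L_a$.
\end{proposition}

\begin{proof}[Proof of part (i) of Theorems \ref{th:1} and \ref{th:2}]
Let $d=\dim L_{\hat a}$ and $\ell=N-d$. By Proposition \ref{pr:constraint}, there are $\ell$ linear combinations of the components of $F_m$ whose gradients at $\hat a$ form a basis of $L_{\hat a}^\perp$. Near $\hat a$, their common zero set $\M$ is a smooth $d$-manifold, tangent to $L_{\hat a}$. It contains $S_m$. If $m=2$, it contains $S$, by Proposition \ref{pr:cs}(i).
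\end{proof}

For the rest of this section, assume the hypotheses of part (ii) of either theorem. By invariance of domain, the disc contains a neighborhood of $\hat a$ in $\M$. After shrinking $\M$, we thus have $\M\subset S$, and $\M\subset S_m$ if $m\ge4$. Define
\begin{equation}\label{eq:Uarho}
U^{a,\varrho}(x,\tau)=U(a+\varrho x,\varrho^2\tau)/\omega_m(\varrho).
\end{equation}

\begin{proposition}[Uniform behavior up to the blow-up time]\label{pr:unif}
After shrinking $\M$, the polynomial $P_{\hat a}$ belongs to a continuous family $(P_a)_{a\in\M}$ of homogeneous polynomials of degree $m$ with the following properties. Each $P_a$ is invariant along $T_a\M$ and positive outside $T_a\M$. Let $\PP_a=e^{-\tau\Delta}P_a$ be the caloric polynomial equal to $P_a$ at $\tau=0$. For each $R>1$, on the set
\begin{equation}\label{eq:region}
\{|x|<R,\ \ 0<\tau<R^2,\ \ \operatorname{dist}(x,T_a\M)^2+\tau>R^{-2}\},
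\end{equation}
we have, as $\varrho\to0$ and uniformly in $a\in\M$:
\begin{itemize}
\item[(i)] $U^{a,\varrho}-\PP_a$ and its gradient tend to $0$ in $L^\infty$, and its Hessian tends to $0$ in $L^{N+3}$;
\item[(ii)] $|\partial_eU^{a,\varrho}|+|\nabla\partial_eU^{a,\varrho}|\le C_R\,\varrho^{1/2}$ for all unit vectors $e\in T_a\M$.
\end{itemize}
\end{proposition}

By (i), $v^*>0$ on short normal segments issuing from $\M$. Hence $S=\M$ near $\hat a$.

\subsection{Part 4: Analyticity and conclusion of the proofs.}
Choose coordinates $(\xi,z)\in\R^\ell\times\R^d$ with $\hat a=0$ and $L_{\hat a}=\{\xi=0\}$. For a small $\delta>0$, let $U_\delta(x,\tau)=\delta^{-2}U(\delta x,\delta^2\tau)$. Then $\tau+U_\delta$ solves \eqref{eq:v}. Its blow-up set is parametrized by $\Gamma(z)=(\gamma(z),z)$, where $\gamma$ and each of its derivatives are $O(\delta)$ on bounded sets. Put
$$r=(|\xi|^2+\tau)^{1/2},\qquad\mu(r)=\frac{\omega_m(\delta r)}{(\delta r)^2},\qquad\vartheta=\frac{\mu(r)r^2}{\tau+\mu(r)r^2},\qquad\alpha=\frac1{N+3}.$$

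\subsubsection*{Step 1: Coordinates attached to a perturbed manifold.}
Let $\mathcal H$ be the space of maps $h\in\mathcal C^{1,\alpha}(\R^d;\mathbb C^N)$ which vanish for $|z|\ge1$. Its norm $\|h\|$ is the H\"older seminorm of $\nabla h$. Fix an even mollifier $\theta$ of mass $1$, supported in the unit ball of $\R^d$. Fix a smooth $\chi$ with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$. The function
$$\tilde h(\xi,z,\tau)=\chi(r)\int h(z-rz')\theta(z')\,dz'$$
vanishes outside $\Omega=\{\tau>0,\ r\le1,\ |z|\le2\}$. As a function of $(r,z)$, it satisfies
\begin{equation}\label{eq:htilde}
|\tilde h|+|\nabla_z\tilde h|\le C\|h\|,\quad|\partial_r\tilde h|\le Cr^\alpha\|h\|,\quad|\nabla_{r,z}^j\tilde h|\le C_jr^{1+\alpha-j}\|h\|\quad(j\ge2).
\end{equation}
For a complex $N\times d$ matrix $J$ close to $J_0=(0,I_d)^T$, let
$$\nu(J)=\pi_JE_0\,(E_0^T\pi_JE_0)^{-1/2},\qquad\pi_J=I-J(J^TJ)^{-1}J^T,\qquad E_0=(I_\ell,0)^T.$$
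This matrix is holomorphic in $J$, and
\begin{equation}\label{eq:nu}
\nu^T\nu=I_\ell,\qquad\nu^TJ=0,\qquad E_0^T\nu=I_\ell+O(|J-J_0|^2).
\end{equation}
We use the regularized normal coordinates
$$\Xi_h(\xi,z,\tau)=\Gamma+\tilde h+\nu\big(\nabla_z(\Gamma+\tilde h)\big)\,\xi.$$
With $D=D_{\xi,z}$, set
$$G=(D\Xi_h^TD\Xi_h)^{-1},\qquad\tilde G=G-\operatorname{diag}(I_\ell,0),\qquad\mathsf b=D\Xi_h^{-1}(\partial_t\Xi_h-G^{ij}\partial_{ij}\Xi_h).$$
For small real $h$, the chain rule shows that $V=U_\delta(\Xi_h,\tau)$ solves
\begin{equation}\label{eq:V}
(\partial_t-\Delta_\xi)V+\Nc_1(V)+\Nc_2(V,h)=0,
\end{equation}
where
$$\Nc_1(V)=q\frac{\nabla_\xi V\cdot\nabla_\xi V}{\tau+V},\qquad\Nc_2(V,h)=-\tilde G^{ij}\partial_{ij}V-\mathsf b\cdot\nabla V+q\frac{\tilde G^{ij}\partial_iV\partial_jV}{\tau+V}.$$
These expressions also make sense for complex $V$ and $h$, all products being bilinear. Let $V_0=U_\delta(\Xi_0,\tau)$ and
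$$\Nc(\phi,h)=\Nc_1(V_0+\phi)-\Nc_1(V_0)+\Nc_2(V_0+\phi,h)-\Nc_2(V_0,0).$$

\subsubsection*{Step 2: Function spaces and the linear estimate.}
For $0<\varrho\le2$ and $|z_0|\le2$, consider the box
$$Q(\varrho,z_0)=\{\tau>0,\ \varrho/2<r<\varrho,\ |z-z_0|<\varrho\}.$$
For $\beta\in\R$, define
$$|f|_\beta=\sup_\Omega\frac{|f|}{\mu(r)r^\beta},\qquad[f]_\beta=\sup_{Q=Q(\varrho,z_0)}\frac1{\mu(\varrho)\varrho^\beta}\Big(\frac1{|Q|}\int_{Q\cap\Omega}|f|^{N+3}\Big)^{\frac1{N+3}}.$$
Let $X,Y_1,Y_2$ be the Banach spaces of complex functions on $\{\tau>0\}$ which vanish outside $\Omega$, with the norms
\begin{gather*}
\|\phi\|_X=|\phi|_2+|\nabla\phi|_1+[\nabla^2\phi]_0+|\nabla_z\phi|_{1+\alpha}+[\nabla\nabla_z\phi]_\alpha,\\
\|f\|_{Y_1}=|f/\vartheta|_0+[\nabla_zf]_{\alpha-1},\qquad\|f\|_{Y_2}=[f]_\alpha.
\end{gather*}
Let $Y=Y_1+Y_2$, with the usual infimum norm. To slide along $S$, we take a small $\zeta\in\R^d$ and set
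$$h_\zeta(z)=\Gamma\big(z+\chi(|z|)\zeta\big)-\Gamma(z)=\big(g_\zeta(z),\chi(|z|)\zeta\big),\qquad\phi_\zeta=U_\delta(\Xi_{h_\zeta},\tau)-V_0.$$

\begin{proposition}[The nonlinear problem]\label{pr:nonlin}
For each small $\delta$, the map $\Nc$ is holomorphic from a neighborhood of $0$ in $X\times\mathcal H$ to $Y$. Moreover, $\phi_\zeta\in X$, and $\|\phi_\zeta\|_X\to0$ as $\zeta\to0$.
\end{proposition}

We identify a $\mathbb C^\ell$-valued function $g$ with $(g,0)\in\mathcal H$.

\begin{proposition}[A linear estimate without loss]\label{pr:lin}
Let $\mathcal A(\phi,g)=(\partial_t-\Delta_\xi)\phi+d\Nc(0)(\phi,g)$. If $\delta$ is small, then
$$\|\phi\|_X+\|g\|\le C\|\mathcal A(\phi,g)\|_Y$$
for all $\phi\in X$ and $(g,0)\in\mathcal H$ such that $\mathcal A(\phi,g)\in Y$.
\end{proposition}

\subsubsection*{Step 3: Conclusion.}
We do not claim that $\mathcal A$ is onto. The next lemma does not need this, because solutions for real $\zeta$ are already known.

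\begin{lemma}\label{lem:ift}
Let $\mathcal X,Y$ be complex Banach spaces, and let $\mathcal F$ be a holomorphic map from a neighborhood of $0$ in $\mathcal X\times\mathbb C^d$ to $Y$, with $\mathcal F(0,0)=0$. Assume that $\mathcal A=d_x\mathcal F(0,0)$ satisfies $\|x\|\le C\|\mathcal Ax\|$. Suppose that $\mathcal F(x(\zeta),\zeta)=0$ for small real $\zeta$, and that $x(\zeta)\to x(0)=0$ as $\zeta\to0$. Then $x(\zeta)$ is real-analytic near $0$.
\end{lemma}

\begin{proof}
Write $\mathcal F=\mathcal Ax-\mathcal R(x,\zeta)$. Since $d_x\mathcal R(0,0)=0$, near the origin we have
\begin{equation}\label{eq:inj}
\|x-x'\|\le2C\|\mathcal F(x,\zeta)-\mathcal F(x',\zeta)\|.
\end{equation}
We construct homogeneous polynomials $x_j(\zeta)$ of degree $j\ge1$ with $\mathcal Ax_j=\mathcal R_j$. Here $\mathcal R_j$ is the term of degree $j$ of $\mathcal R(x_{<j}(\zeta),\zeta)$, and $x_{<j}=\sum_{i<j}x_i$. Once $x_{<j}$ is known, $\mathcal F(x_{<j},\zeta)=O(|\zeta|^j)$. By \eqref{eq:inj}, $x(\zeta)-x_{<j}(\zeta)=O(|\zeta|^j)$ for real $\zeta$, and therefore
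$$\mathcal A\big(x(\zeta)-x_{<j}(\zeta)\big)=\mathcal R_j(\zeta)+O(|\zeta|^{j+1}).$$
The range of $\mathcal A$ is closed, so it contains the coefficients of $\mathcal R_j$. This defines $x_j$.

Choose $M$ such that the multilinear Taylor term of $\mathcal R$ of bidegree $(i,k)$ has norm at most $M^{i+k}$. The scalar equation $\mathsf x=C\sum M^{i+k}\mathsf x^i\sigma^k$, with the sum over $(i,k)\ne(0,0),(1,0)$, has an analytic solution $\mathsf x(\sigma)$ with $\mathsf x(0)=0$. By induction, its $j$-th coefficient bounds $\sup_{|\zeta|\le1}\|x_j(\zeta)\|$. Thus $\sum x_j$ converges near $0$ to a solution, which is $x(\zeta)$ by \eqref{eq:inj}.
\end{proof}

\begin{proof}[Proof of part (ii) of Theorems \ref{th:1} and \ref{th:2}]
Fix a small $\delta$. Let $\mathcal X$ be the Banach space of pairs $(\phi,g)$ with norm $\|\phi\|_X+\|(\partial_t-\Delta_\xi)\phi\|_Y+\|g\|$, and let
$$\mathcal F(\phi,g,\zeta)=(\partial_t-\Delta_\xi)\phi+\Nc\big(\phi,(g,\chi(|z|)\zeta)\big).$$
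By \eqref{eq:V}, $\mathcal F(\phi_\zeta,g_\zeta,\zeta)=0$. This equation and Proposition \ref{pr:nonlin} show that $(\phi_\zeta,g_\zeta)\to0$ in $\mathcal X$. Since $d\Nc(0)$ is bounded, Proposition \ref{pr:lin} controls the full norm of $\mathcal X$. Lemma \ref{lem:ift} now shows that $g_\zeta(0)=\gamma(\zeta)-\gamma(0)$ is analytic near $\zeta=0$. Hence $S=\M$ is analytic near $\hat a$.
\end{proof}

\section{Proofs of Propositions \ref{pr:ode}--\ref{pr:lin}.}\label{sec:3}

\subsection{ODE behavior for an arbitrary power.}
We prove Proposition \ref{pr:ode}, starting with the Liouville theorem.

\begin{lemma}\label{lem:liouville}
A positive solution of \eqref{eq:v} in $\RN\times(-\infty,0)$ with $\Q\le\eps_0$ does not depend on $x$.
\end{lemma}

\begin{proof}
Let $\mathcal P=\partial_t-\Delta+2qv^{-1}\nabla v\cdot\nabla-qv^{-2}|\nabla v|^2$. For a unit vector $e$, differentiation of \eqref{eq:v} gives
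$$\mathcal Pv_t=0,\qquad\mathcal Pv_{ee}=-\frac{2q}v\Big|\nabla v_e-\frac{v_e\nabla v}v\Big|^2.$$
Suppose that $M=\sup v_{ee}/(-v_t)$, which is finite, is positive. Translate the points of a maximizing sequence to $(0,0)$, and rescale so that $v(0,0)=1$. We have $|\nabla\sqrt v|\le1$ and $\frac12\le-v_t\le\frac32$, hence $v\ge|t|/2$. So a subsequence converges smoothly in $\{t<0\}$ and in a backward neighborhood of $(0,0)$.

For the limit, $v_{ee}+Mv_t$ is a nonpositive subsolution which vanishes at $(0,0)$. By the strong maximum principle, it vanishes for $t<0$. Then $v_{ee}\ge M/2$, and the identity above gives $(\log v)_{ee}=0$. These two properties cannot hold on a whole line. Hence $v_{ee}\le0$ for every $e$. A positive concave function on $\RN$ is constant.
\end{proof}

We also use the energy of Giga and Kohn \cite{GK87}. For a center $(x',t')$ with $t'\le T$, let $w(y,\sigma)=(t'-t)^{\frac1{p-1}}u(x'+y\sqrt{t'-t},t)$, where $\sigma=-\log(t'-t)$, and
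$$E(\sigma)=\Big\langle\tfrac12|\nabla w|^2+\tfrac1{2(p-1)}w^2-\tfrac1{p+1}|w|^{p+1}\Big\rangle.$$
For every $p>1$, $E$ is nonincreasing and $\frac12\langle w^2\rangle'=-2E+\frac{p-1}{p+1}\langle|w|^{p+1}\rangle$. Since $w$ is global, Jensen's inequality forces $E\ge0$ and $\langle w^2\rangle\le CE^{2/(p+1)}$. Integrating the identity, we get
\begin{equation}\label{eq:GK}
\int_\sigma^{\sigma+1}\langle|\nabla w|^2+w^2\rangle\le C\big(E(\sigma)+E(\sigma)^{\frac2{p+1}}\big).
\end{equation}
As $u(T/2)\in W^{1,\infty}$, these energies are uniformly bounded for $t'\ge3T/4$ and $t\ge T/2$.

\medskip
\noindent\emph{Step 1: A first bad point.} Call a point \emph{good} if $u>0$, $\Q<\eps_0$ and $v>\tau/(p+1)$ there. By \eqref{eq:kappa} and parabolic regularity, there are $\tau_n\le n^{-2}$ such that all points with $|x-\hat a|\le2n\sqrt\tau$ and $\tau\le n\tau_n$ are good and satisfy $v\le2\tau$. We claim that, for large $n$, all points of
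$$\mathcal D_n=\{|x-\hat a|\le n(\sqrt{\tau_n}+\sqrt\tau),\ 0<\tau\le n\tau_n\}$$
are good.

Otherwise, along a subsequence, let $(x_n,t_n)\in\mathcal D_n$ be an earliest point which is not good. Then $T-t_n<\tau_n$. Until time $t_n$, $u$ increases in $\mathcal D_n$. So $u(x_n,t_n)>0$ and $\sigma_n=v(x_n,t_n)\le2\tau_n$. Set
$$u_n(x,t)=\sigma_n^{\frac1{p-1}}u(x_n+\sqrt{\sigma_n}\,x,t_n+\sigma_nt),\qquad T_n=(T-t_n)/\sigma_n\le p+1.$$
Either $T_n=p+1$, or $\Q=\eps_0$ at the origin for $u_n$.

At a time $t<0$, the rescaled domain contains the ball centered at $0$ of radius $n(\sqrt{T_n-t}-\sqrt{T_n})$, for large $n$. These radii tend to infinity. In that domain the corresponding functions $v_n$ satisfy $v_n(0,0)=1$, $|\nabla\sqrt{v_n}|\le1$ and $\frac12\le-\partial_tv_n\le\frac32$. They are therefore locally bounded above and away from zero in $\{t<0\}$. By Lemma \ref{lem:liouville},
\begin{equation}\label{eq:odelimit}
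u_n\to\kappa(1-t)^{-\frac1{p-1}}\quad\text{in }\mathcal C^\infty_{loc}(\RN\times(-\infty,0)).
\end{equation}

\medskip
\noindent\emph{Step 2: The two alternatives are impossible.} Fix $0<\eta\le\frac12$. By \eqref{eq:GK},
$$\sup_{n,\,x'}\int_{-2\eta}^{-\eta}\int_{B(x',1)}(|\nabla u_n|^2+u_n^2)\,dx\,dt<\infty.$$
This controls the Gaussian tails of the positive terms of the energy. Consider centers with $|x'|\le2$ and $-\eta/2\le t'\le T_n$. Uniformly for such centers, the mean of the energy of $u_n$ over $t\in[-2\eta,-\eta]$ is thus at most that of the limit \eqref{eq:odelimit}, plus $o(1)$. For the limit,
$$w^{p-1}=\frac{t'-t}{(p-1)(1-t)}.$$
If $t'=p+1$, this exceeds $\frac{p+1}{2(p-1)}$ and the energy is negative. Hence $T_n<p+1$ for large $n$.

For $t'\le0$, we obtain $E\le C\eta^{2/(p-1)}$ at all times $t\ge-\eta$, when $n$ is large. For small $\eta$, this bounds $u_n$ on $B(0,1)\times[-\eta/4,0]$, by the usual small energy argument (compare \cite{CDZ07}). Indeed, suppose not. Let $(x',t')$ maximize $\mathsf d^{2/(p-1)}|u_n|$, where $\mathsf d$ is the parabolic distance to the parabolic boundary of $B(0,2)\times[-\eta/2,0]$. The maxima tend to infinity along a subsequence. Rescale at $(x',t')$ so that $|u_n(x',t')|=1$. The new solution is bounded by $2$ in the backward unit cylinder, so its modulus is at least $\frac12$ in a fixed smaller one. The left side of \eqref{eq:GK} is then at least $c(N,p)>0$ at the corresponding scale. This is impossible for small $\eta$.

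Thus \eqref{eq:odelimit} holds in $\mathcal C^2$ up to $t=0$ near the origin, and $\Q(x_n,t_n)\to0$. This contradiction proves the claim.

\medskip
Fix a large $n$. Then $u\ge1$ and $\Q\le\eps_0$ for $|x-\hat a|\le n\sqrt{\tau_n}$ and $\tau\le\tau_n$. Take $8\delta_0=n\sqrt{\tau_n}$. If $v\to0$ along a sequence with $|x-\hat a|\le4\delta_0$, we rescale as in Step 1. The convergence is now smooth up to $t=0$ near the origin, and Lemma \ref{lem:liouville} gives $\Q\to0$. Proposition \ref{pr:ode} follows.\hfill$\square$

\subsection{Construction of the center-stable projection.}
We prove Proposition \ref{pr:cs}. Equations are understood in Duhamel form, among functions for which $\|\cdot\|_1'$ is locally bounded in $s$.

\medskip
\noindent\emph{Step 1: A modified nonlinearity.} Take a smooth function $\mathsf k\ge\frac14$, with $\mathsf k(Z)=1+Z$ for $Z\ge-\frac12$ and $\mathsf k$ constant for $Z\le-1$. Take $\mathsf g\in\mathcal C_c^\infty(\RN)$ with $\mathsf g(x)=|x|^2$ for $|x|\le1$. Put
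$$H_s(Z,x)=q\,\eps(s)^2\,\mathsf k(Z)\,\mathsf g\Big(\frac x{\eps(s)\mathsf k(Z)}\Big).$$
Then $H_s(0,0)=0$ and, on all of $\R\times\RN$,
\begin{equation}\label{eq:H}
|dH_s|\le C_0\,\eps(s),\qquad|d^jH_s|\le C_j\,s^j.
\end{equation}
By \eqref{eq:vstar}, $Z_a\ge-\frac12$ everywhere, and $|\nabla Z_a|\le\eps(1+Z_a)$ for $|y|\le\delta_0e^{s/2}$. Hence
\begin{equation}\label{eq:Z}
\partial_sZ_a-\Lc Z_a=-H_s(Z_a,\nabla Z_a)+f_a=-q\frac{|\nabla Z_a|^2}{1+Z_a}+\bar f_a,
\end{equation}
where $f_a$ and $\bar f_a$ vanish for $|y|\le\delta_0e^{s/2}$. Since $1\le u\le C\tau^{-1/(p-1)}$, interior estimates bound each space derivative of $\chi_0U$ by a power of $1/\tau$. So $f_a$, $\bar f_a$ and all their derivatives in $a$ and $y$ are bounded in $e^{-Ks}\E$, for every $K$.

Also, $|\nabla\sqrt v|\le1$ and \eqref{eq:vstar} give
\begin{equation}\label{eq:Zbound}
|Z_a|+|\nabla Z_a|\le C(1+|y|^2)\quad\text{whenever }v^*(a)\le e^{-s}.
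\end{equation}

\medskip
\noindent\emph{Step 2: Linear estimates.} For $j\ge0$, $k>0$ and $\sigma>0$,
\begin{equation}\label{eq:semi}
\begin{aligned}
\|e^{\sigma\Lc}(1-\Pi_j)g\|_k'&\le C_{j,k}(1+\sigma^{-1/2})e^{(1-j)\sigma/2}\|g\|_k,\\
\|e^{-\sigma\Lc}\Pi g\|_k'&\le C_ke^{-\sigma/2}\|g\|_1.
\end{aligned}
\end{equation}
The second bound is immediate. For $\sigma\le1$, the first follows from Mehler's formula
$$e^{\sigma\Lc}g(y)=e^\sigma\int g\big(e^{-\sigma/2}y+\sqrt{1-e^{-\sigma}}\,x\big)\rho(x)\,dx.$$
For $\sigma\ge1$, this formula gives $\|\nabla^{j+1}e^{\sigma\Lc}g\|_k\le Ce^{(1-j)\sigma/2}\|g\|_k$. We then integrate, using that the derivatives of order at most $j$ of a function in $\ker\Pi_j$ have mean zero.

Consider the Lyapunov--Perron operator
$$\mathcal Gg(s)=\int_{s_0}^se^{(s-\sigma)\Lc}(1-\Pi)g(\sigma)\,d\sigma-\int_s^\infty e^{(s-\sigma)\Lc}\Pi g(\sigma)\,d\sigma.$$
Let $\mathsf w>0$ be a weight with $K\eps\le\mathsf w'/\mathsf w\le\frac12-K\eps$. On each side of $s$, the integral of $\eps(\sigma)\exp(-K|\int_\sigma^s\eps|)$ is at most $1/K$. So \eqref{eq:semi} gives
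\begin{equation}\label{eq:green}
\|g(s)\|_1\le\eps(s)\mathsf w(s)\ \text{for all }s\quad\Longrightarrow\quad\|\mathcal Gg(s)\|_1'\le C\big(K^{-1}+\eps(s_0)\big)\mathsf w(s).
\end{equation}
We fix $K$, then $s_0$, so that the last constant is at most $1/(2C_0)$ and $K\eps(s_0)\le\frac18$.

Now let $|b|,|c|\le C_0\eps(s)$, and consider
\begin{equation}\label{eq:lin}
\partial_s\phi=\Lc\phi+b\cdot\nabla\phi+c\phi+g,\qquad(1-\Pi)\phi(s_0)=(1-\Pi)\phi_0.
\end{equation}
Assume that $g\in\E$ and that $\|\phi_0\|_k'<\infty$ for all $k>0$. The solutions with $\|\phi\|_1'=O(e^{s/4})$ are the fixed points of
\begin{equation}\label{eq:LP}
\phi\mapsto e^{(s-s_0)\Lc}(1-\Pi)\phi_0+\mathcal G(b\cdot\nabla\phi+c\phi+g).
\end{equation}
By \eqref{eq:green}, there is exactly one. Taking $\mathsf w'/\mathsf w=\max(\eta,K\eps)$ shows that $\|\phi\|_1'=O(e^{\eta s})$ for all small $\eta>0$. For any other $k>0$, the Cauchy problem preserves the finiteness of $\|\cdot\|_k'$, and
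$$\|\phi(s)\|_k'\le C_k\Big(|\Pi\phi(s)|+\|\phi_0\|_k'+\int_{s_0}^s\big(1+(s-\sigma)^{-1/2}\big)\big(\eps\|\phi\|_k'+\|g\|_k\big)\,d\sigma\Big).$$
Use Gronwall's lemma on a bounded interval, and absorb the term $\eps\|\phi\|_k'$ beyond it. We get $\|\phi\|_k'=O(e^{\eta s})$. Thus $\phi\in\E^1$, and each of its seminorms is bounded by finitely many seminorms of $(\phi_0,g)$, uniformly in $b$ and $c$.

Finally, let $\phi$ be any solution with $g=0$ and $\phi(s_0)$ affine. On $[s_0,s]$ we have
$$\phi(\sigma)=e^{(\sigma-s)\Lc}\Pi\phi(s)+\mathcal G\big(\mathbf 1_{[s_0,s]}(b\cdot\nabla\phi+c\phi)\big)(\sigma).$$
Estimate \eqref{eq:green} with $\mathsf w=e^{3\sigma/8}$ gives \eqref{eq:cone}.

\medskip
\noindent\emph{Step 3: The map $\hat Z_a$.} By \eqref{eq:H} and \eqref{eq:green}, the equation
$$\hat Z_a=e^{(s-s_0)\Lc}(1-\Pi)Z_a(s_0)+\mathcal G\big(f_a-H_s(\hat Z_a,\nabla\hat Z_a)\big)$$
has a unique solution with $\|\hat Z_a\|_1'=O(e^{s/4})$. It solves the first equation in \eqref{eq:Z}, and $\lambda(a)$ is affine. By the mean value formula, it also solves a problem \eqref{eq:lin}. So it is bounded in $\E^1$.

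In the same way, $\hat Z_{a'}-\hat Z_a$ solves \eqref{eq:lin} with data $O(|a'-a|)$, so it is $O(|a'-a|)$ in $\E^1$. Subtract from it the solution of the formally differentiated problem. The remainder solves \eqref{eq:lin} with data $O(|a'-a|^2)$, by \eqref{eq:H} and because $\E$ is an algebra. Hence $a\mapsto\hat Z_a$ is differentiable, and its derivatives solve \eqref{eq:lin} with $(c,b)=-dH_s(\hat Z_a,\nabla\hat Z_a)$.

The same difference argument shows that the fixed point of \eqref{eq:LP} is $\mathcal C^j$ in a parameter when the data and the coefficients $b,c\in\E$ are. By \eqref{eq:H}, our coefficients are $\mathcal C^j$ when $\hat Z_a$ is. By induction, $a\mapsto\hat Z_a$ is $\mathcal C^\infty$.

If $a\in S$, then \eqref{eq:Zbound} and uniqueness give $\hat Z_a=Z_a$. This is (i). For any $a$, the difference $Z_a-\hat Z_a$ solves \eqref{eq:lin} with $g=0$ and initial value $\lambda(a)$. On bounded time intervals, the coefficients are smooth in $a$. Differentiate this equation in $a$. Under the assumption of (ii), the derivatives of $Z_a-\hat Z_a$ of order less than $n$ vanish successively, by uniqueness for the Cauchy problem. Those of order $n$ then solve the homogeneous equation with affine data. Step 2 gives (ii).\hfill$\square$

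\subsection{The constraint at points of order $m$.}
We prove Proposition \ref{pr:constraint}. The next lemma carries estimates from similarity variables up to time $T$. It plays the role of the extension estimate in \cite{V92}.

\begin{lemma}\label{lem:prop}
Let $a\in S$ and $n\ge2$, and define $U^{a,\varrho}$ by \eqref{eq:Uarho} with $\omega_n$. Put $s=-\log\varrho^2$ and $\Lambda=\varrho^2/\omega_n(\varrho)$. Let $\PP$ be a caloric polynomial and $e$ a unit vector. For small $\varrho$, $|x|\le\delta_0/\varrho$ and $0<\tau\le1$,
\begin{align}
|U^{a,\varrho}-\PP|&\le Ce^{|x|}\big(\|\Lambda Z_a(s)-\PP(\cdot,1)\|_1+\eps(s)\big),\label{eq:prop1}\\
|\partial_eU^{a,\varrho}|&\le C\tau^{-1/4}e^{|x|}\big(\Lambda\|\partial_eZ_a(s)\|_1+\varrho\big).\label{eq:prop2}
\end{align}
The estimates are uniform in $a$, and for $\PP$ of bounded degree with bounded coefficients.
\end{lemma}

\begin{proof}
The function $W=U^{a,\varrho}$ equals $\Lambda Z_a(s)$ at $\tau=1$, and
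\begin{equation}\label{eq:W}
(\partial_t-\Delta)W=-q\frac{|\nabla W|^2}{\Lambda\tau+W}=b\cdot\nabla W,\qquad|b|\le q\,\eps(s)\,\tau^{-1/2}.
\end{equation}
For a large $C_1$, the function $\Psi=\exp\big(\sqrt{1+|x|^2}+C_1(1-\sqrt\tau)\big)$ satisfies
$$(\partial_t-\Delta)\Psi\ge\tau^{-1/2}(|\nabla\Psi|+\Psi).$$
The difference $W-\PP$ solves the linear equation in \eqref{eq:W} with the source $b\cdot\nabla\PP=O(\eps(s)\tau^{-1/2}\Psi)$. The function $\partial_eW$ solves an equation with drift $2b$ and potential $|b|^2/q\le1/(4\tau)$. On $|x|=\delta_0/\varrho$, both functions are $O(\varrho^{-C})$, hence at most $\varrho\Psi\le\eps(s)\Psi$. Compare them with multiples of $\Psi$ and of $\tau^{-1/4}\Psi$, respectively.
\end{proof}

\noindent\emph{The case $m=2$.} We know that $\lambda(a)=0$. If $\partial_e\lambda(a)=0$, then $\partial_eZ_a\in e^{-s/2}\E^1$ by \eqref{eq:phi}. By \eqref{eq:prop2},
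$$U^{a,\varrho}(e,\tau)-U^{a,\varrho}(0,\tau)=O(\varrho^{1/2}\tau^{-1/4}).$$
By \eqref{eq:vstar}, $|U^{a,\varrho}(\cdot,\tau)-U^{a,\varrho}(\cdot,0)|\le\Lambda\tau/2$. Take $\tau=\varrho$ and use \eqref{eq:final}. We find $P_a(e)=0$, that is, $e\in L_a$.

\medskip
\noindent\emph{The case $m\ge4$.} Let $a'\notin S$ be close to $a$. Apply \eqref{eq:cone} at $a'$, with $n=0$, $\sigma=s_0$ and $e^{-s}=v^*(a')$. By \eqref{eq:Zbound} and \eqref{eq:final},
$$|\lambda(a')|\le Cv^*(a')^{1/3}=O(|a'-a|^{4/3}).$$
Thus $d\lambda(a)=0$, and $\nabla Z_a\in e^{-s/2}\E$ by \eqref{eq:phi}. The mean $\langle Z_a\rangle$ is bounded, so we can integrate its equation from $s=\infty$. This gives $Z_a\in e^{-s/2}\E^1$. These bounds, and those which follow, are uniform for $a\in S_m$.

Suppose that $Z_a\in e^{(1-n/2)s}\E^1$ for some $n$ with $3\le n\le m$. The right side of \eqref{eq:Z} then lies in $e^{(2-n)s}\E\subset e^{(1-n)s/2}\E$. Integrate the Hermite modes of degree at most $n$ from infinity, and use \eqref{eq:semi} with $j=n$ for the others. We obtain a homogeneous polynomial $P$ of degree $n$ such that
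$$Z_a-e^{(1-n/2)s}e^{-\Delta}P\in e^{(1-n)s/2}\E^1.$$
By \eqref{eq:prop1}, $\varrho^{-n}v^*(a+\varrho x)\to P(x)$. If $n<m$, \eqref{eq:final} gives $P=0$, and we may replace $n$ by $n+1$. If $n=m$, it gives $P=P_a$. Hence
\begin{equation}\label{eq:expansion}
Z_a-e^{(1-m/2)s}e^{-\Delta}P_a\quad\text{is bounded in }e^{(1-m)s/2}\E^1,\text{ uniformly for }a\in S_m.
\end{equation}
In particular, $P_a$ is continuous on $S_m$, as a uniform limit of continuous functions of $a$.

If $\mathsf D$ has order $n\le m-2$, then \eqref{eq:expansion} and integration by parts give $\Pi\phi=O(e^{s/4})$ in \eqref{eq:phi}. By \eqref{eq:cone} and induction on $n$, $\mathsf D\lambda(a)=0$. So $F_m(a)=0$. If also $\partial_eF_m(a)=0$, Proposition \ref{pr:cs}(ii) gives $\partial^\beta\partial_eZ_a\in e^{(1-m)s/2}\E^1$ for $|\beta|=m-2$. Apply $\Pi$ and compare with \eqref{eq:expansion}. We get $\partial^\beta\partial_eP_a=0$ for all these $\beta$, so $e\in L_a$.\hfill$\square$

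\subsection{Uniform behavior along the blow-up set.}
We prove Proposition \ref{pr:unif}. With the notation of Lemma \ref{lem:prop} for $n=m$, we first show that
\begin{equation}\label{eq:inner}
\|\Lambda Z_a(s)-\PP_a(\cdot,1)\|_1\to0,\qquad\Lambda\|\partial_eZ_a(s)\|_1\le C\varrho^{1/2}\quad(e\in T_a\M,\ |e|=1).
\end{equation}
All estimates are uniform for $a\in\M$ near $\hat a$.

For $m\ge4$, $F_m$ vanishes on $\M$, so $T_a\M\subset L_a$. By continuity, $P_a>0$ outside $T_a\M$. Then \eqref{eq:inner} follows from \eqref{eq:expansion}.

\medskip
\noindent\emph{Step 1: Proof of \eqref{eq:inner} for $m=2$.} For subcritical $p$, a uniform expansion of this kind is in \cite{Z02a}. Let $\pi_a$ be the projection on the normal space of $\M$ at $a$, and let $P_a(x)=|\pi_ax|^2/(4q)$. Since $\lambda=0$ on $\M$, \eqref{eq:phi} gives
\begin{equation}\label{eq:tang}
\|\partial_eZ_a\|_1'\le Ce^{-3s/8}\quad\text{for unit tangent vectors }e.
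\end{equation}
This proves the second part of \eqref{eq:inner}. Also, $\|Z_a\|_1'\to0$, by Proposition \ref{pr:ode} and \eqref{eq:Zbound}.

Let $e$ be a unit normal vector. Proposition \ref{pr:constraint} at $\hat a$ and continuity give $|\partial_e\lambda(a)|\ge c>0$. Take $\mathsf D=\partial_e$ in \eqref{eq:phi}, and write $\Pi\phi=\phi_0+\phi_1\cdot y$. By \eqref{eq:cone}, $|\Pi\phi|\ge ce^{3s/8}$. Since $\phi(s_0)$ is affine, Duhamel's formula, \eqref{eq:semi} and \eqref{eq:cone} give $\|(1-\Pi)\phi\|_1'=o(|\Pi\phi|)$. Moreover,
$$|\phi_0'-\phi_0|+|\phi_1'-\tfrac12\phi_1|\le C\eps(s)(|\phi_0|+|\phi_1|).$$
Fix $\eta>0$. If $|\phi_0|\ge\eta|\phi_1|$ at a time which is large in terms of $\eta$, this inequality persists and $|\phi_0|$ grows faster than $e^{3s/4}$. That contradicts $\Pi\phi=O(e^{s/2})$. Hence $\phi_0=o(|\phi_1|)$.

Let $B(s)$ be the symmetric operator $\pi_a\langle\nabla^2Z_a\rangle\pi_a$ on the normal space. These estimates and \eqref{eq:tang} show that, for unit normal vectors $e$,
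\begin{equation}\label{eq:B}
|Be|\ge ce^{-s/8},\quad\|\partial_eZ_a-Be\cdot y\|_1'=o(|Be|),\quad\|\nabla Z_a-B\pi_ay\|_1=o(|B|).
\end{equation}
Differentiate the second equation in \eqref{eq:Z} in the direction $e$, and integrate against $\frac12\pi_ay\,\rho$. Since $\langle y_iy_j\rangle=2\delta_{ij}$, we get
\begin{equation}\label{eq:riccati}
B'e=-2qB^2e+o(|B|\,|Be|).
\end{equation}
The largest and smallest eigenvalues $\beta_\pm$ of $B$ thus satisfy $\beta_\pm'=-2q\beta_\pm^2+o(|B|^2)$ almost everywhere. For large $s$, their sum decreases. It tends to $0$, so it is positive, and the operator norm $|B|$ equals $\beta_+$. Then $(1/\beta_+)'=2q+o(1)$. With the lower bound in \eqref{eq:B} at a fixed time, this gives $|B|\sim1/(2qs)$.

Now \eqref{eq:riccati} yields $(B^{-1})'=2qI+o(1/s)|B^{-1}|$. Gronwall's lemma gives $B^{-1}=O(s)$, and then $B^{-1}=2qs(I+o(1))$. So $\|s\nabla Z_a-\nabla P_a\|_1\to0$. Finally, $\langle Z_a\rangle'=\langle Z_a\rangle+O(s^{-2})$ and $\langle Z_a\rangle$ is bounded, so $\langle Z_a\rangle=O(s^{-2})$. Since $\Lambda=s$ and $\langle\PP_a(\cdot,1)\rangle=0$, we obtain \eqref{eq:inner}.

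\medskip
\noindent\emph{Step 2: Estimates up to the blow-up time.} By \eqref{eq:prop1} and \eqref{eq:inner}, $U^{a,\varrho}-\PP_a\to0$ uniformly on bounded sets. Values $\tau>1$ are reached by replacing $\varrho$ with a fixed multiple.

Since $\Lambda\to\infty$ and $P_a>0$ outside $T_a\M$, we have $\Lambda\tau+U^{a,\varrho}\ge c_R(1+\Lambda\tau)$ on the set \eqref{eq:region}. There, $U^{a,\varrho}$ is a bounded solution of \eqref{eq:W}, whose right side grows at most quadratically in the gradient, uniformly in $\varrho$. The interior gradient estimate \cite[Chapter V, \S3]{LSU} bounds $\nabla U^{a,\varrho}$ on smaller sets of the same form, up to the final time $\tau=0$. The right side of \eqref{eq:W} is then $O((1+\Lambda\tau)^{-1})$, which tends to $0$ in $L^{N+3}$. Interior $W^{2,1}_{N+3}$ estimates and the Sobolev embedding give (i).

By \eqref{eq:prop2} and \eqref{eq:inner}, $\partial_eU^{a,\varrho}=O(\varrho^{1/2})$ in $L^2$ on these sets, for unit tangent vectors $e$. The coefficients of its linear equation are now known to be bounded there. Interior estimates give (ii).\hfill$\square$

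\subsection{The nonlinear problem.}
We prove Proposition \ref{pr:nonlin}. Given a box $Q(\varrho,z_0)$, write
$$f^\sharp(\xi,z,\tau)=\frac{f(\varrho\xi,z_0+\varrho z,\varrho^2\tau)}{\mu(\varrho)\varrho^2}.$$
In the rest of the paper, \emph{locally} means on compact subsets of $\{\tau\ge0,\ r>0\}$, unless another set is named.

\medskip
\noindent\emph{Step 1: The real family.} Let $V_\zeta=V_0+\phi_\zeta$, $a'=(\Gamma+h_\zeta)(z_0)$ and $J=\nabla(\Gamma+h_\zeta)(z_0)$. Then $a=\delta a'$ lies in $S$, and the columns of $J$ span $T_aS$. As $h_\zeta$ is smooth,
$$\varrho^{-1}\big(\Xi_{h_\zeta}(\varrho\xi,z_0+\varrho z,\varrho^2\tau)-a'\big)=\nu(J)\xi+Jz+O(\varrho)$$
locally in $\mathcal C^2$. For $\zeta=0$, the error is $O(\delta\varrho)$. The function $V_\zeta^\sharp$ is the composition of $U^{a,\delta\varrho}$ with this map. So Proposition \ref{pr:unif} gives the following, locally, as $\varrho\to0$, uniformly in $z_0$ and in small $\zeta$:
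\begin{equation}\label{eq:Vsharp}
\begin{aligned}
&V_\zeta^\sharp-\PP_a(\nu(J)\xi,\tau)\to0\quad\text{in the sense of Proposition \ref{pr:unif}(i)},\\
&\|\nabla_zV_\zeta^\sharp\|_{L^\infty}+\|\nabla\nabla_zV_\zeta^\sharp\|_{L^{N+3}}=O(\varrho^{1/2}).
\end{aligned}
\end{equation}
For $\zeta=0$, the same holds as $\delta\varrho\to0$, with $O((\delta\varrho)^{1/2})$ in the second line. Since $\alpha<\frac12$, we have for small $\delta$
\begin{equation}\label{eq:V0}
\begin{gathered}
|V_0|_2+|\nabla V_0|_1+[\nabla^2V_0]_0\le C,\qquad|\nabla_zV_0|_{1+\alpha}+[\nabla\nabla_zV_0]_\alpha\le C\delta^{1/2},\\
\tau+V_0\ge c\big(\tau+\mu(r)r^2\big)\quad\text{on }\Omega.
\end{gathered}
\end{equation}
The last bound uses $v\ge\tau/2$ and the positivity of $P_a$ in the normal directions.

Fix $\delta$. By \eqref{eq:Vsharp} and the continuity of $P_a$, the region $\{r\le r_1\}$ contributes arbitrarily little to $\|\phi_\zeta\|_X$ when $r_1$ and $\zeta$ are small. For fixed $r_1$, the contribution of $\{r\ge r_1\}$ tends to $0$ with $\zeta$, because $U$ is smooth up to $\tau=0$ away from $S$. Hence $\|\phi_\zeta\|_X\to0$.

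\medskip
\noindent\emph{Step 2: Holomorphy.} Let $h\in\mathcal H$ be small and complex, and now let $J=\nabla_z(\Gamma+\tilde h)$. By \eqref{eq:htilde},
$$D_\xi\Xi_h=\nu(J)+O(r^\alpha),\qquad D_z\Xi_h=J+O(r^\alpha),\qquad|\partial_t\Xi_h|+|D^2\Xi_h|=O(r^{\alpha-1}).$$
By \eqref{eq:nu}, the blocks of $\tilde G$ and the vector $\mathsf b$ satisfy
\begin{equation}\label{eq:G}
|\tilde G^{\xi\xi}|+|\tilde G^{\xi z}|\le Cr^\alpha,\qquad|\tilde G^{zz}|\le C,\qquad|\mathsf b|\le Cr^{\alpha-1}.
\end{equation}
Let $V=V_0+\phi$ with $\|\phi\|_X$ small. By \eqref{eq:V0}, $|\tau+V|\ge c(\tau+\mu r^2)$, and so
\begin{equation}\label{eq:ratio}
|\nabla V|/|\tau+V|\le C\vartheta/r.
\end{equation}
It follows that
$$|\Nc_1(V)|\le C\mu\vartheta,\qquad|\nabla_z\Nc_1(V)|\le C\vartheta\big(r^{-1}|\nabla\nabla_zV|+r^{-2}|\nabla_zV|\big),$$
$$|\Nc_2(V,h)|\le C\big(r^\alpha|\nabla^2V|+|\nabla_z^2V|+\mu r^\alpha\big).$$
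So the two differences in the definition of $\Nc$ are bounded in $Y_1$ and in $Y_2$, respectively. They vanish outside $\Omega$. They depend holomorphically on $(\phi,h)$ at each point, and so does the $z$-gradient of the first. By Cauchy's formula, they are holomorphic as maps into $Y_1$ and $Y_2$. The bounds and the neighborhood are independent of $\delta$.\hfill$\square$

\subsection{The linear estimate.}
We prove Proposition \ref{pr:lin} by contradiction. Suppose that there are $\delta_n\to0$ and $(\phi_n,g_n)$ with
$$\|\phi_n\|_X+\|g_n\|=1,\qquad\|\mathcal A(\phi_n,g_n)\|_Y\to0.$$
Put $\mathcal V=d\Nc_1(V_0)$ and $\mathcal K=d_h\Nc_2(V_0,0)$. Thus
$$\mathcal V\phi=2q\frac{\nabla_\xi V_0\cdot\nabla_\xi\phi}{\tau+V_0}-q\frac{|\nabla_\xi V_0|^2}{(\tau+V_0)^2}\phi.$$
The estimates of the previous subsection give
\begin{equation}\label{eq:VK}
|\mathcal V\phi|\le C\vartheta\Big(\frac{|\nabla\phi|}r+\frac{|\phi|}{r^2}\Big),\quad[\vartheta^{-1}\nabla_z\mathcal V\phi]_{\alpha-1}\le C\|\phi\|_X,\quad[\mathcal Kg]_\alpha\le C\|g\|.
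\end{equation}
For $h=0$, the blocks $\tilde G^{\xi\xi}$ and $\tilde G^{\xi z}$ are $O(\delta r)$, while $\tilde G^{zz}-I$ and $\mathsf b$ are $O(\delta)$. With \eqref{eq:V0}, this shows that $d_V\Nc_2(V_0,0)+\Delta_z$ has norm $O(\delta^{1/2})$ from $X$ to $Y_2$. Therefore
\begin{equation}\label{eq:main}
(\partial_t-\Delta)\phi_n+\mathcal V\phi_n+\mathcal Kg_n=f_{1,n}+f_{2,n},\qquad\|f_{1,n}\|_{Y_1}+\|f_{2,n}\|_{Y_2}\to0.
\end{equation}

We rescale along an arbitrary sequence of boxes $Q(\varrho_n,z_n)$, and pass to subsequences freely. Note that $\mu(\varrho_n)\to0$ and $\mu(\varrho_nr)/\mu(\varrho_n)\to r^{m-2}$. The rescaled $\vartheta$ tends to $0$ on compact subsets of $\{\tau>0\}$. By \eqref{eq:Vsharp}, $V_0^\sharp\to\PP=\PP_{\hat a}(\xi,\tau)$.

\medskip
\noindent\emph{Step 1: The displacement of the manifold.} Fix $j$ and let $\varphi_n=\varrho_n^{-\alpha}\partial_{z_j}\phi_n^\sharp$. It converges weakly to a function $\varphi$ with $|\varphi|\le r^{m-1+\alpha}$. Rescale \eqref{eq:main} and apply $\varrho_n^{-\alpha}\partial_{z_j}$. By \eqref{eq:VK}, the contributions of $\mathcal V\phi_n$, $f_{1,n}$ and $f_{2,n}$ tend to $0$ as distributions in $\{\tau>0\}$. It remains to find the limit of $\varrho_n^{2-\alpha}(\mathcal Kg_n)^\sharp$.

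Assume first that $\varrho_n\to0$. The cutoff $\chi(r)$ then plays no role, and $\mathcal Kg$ at a point depends only on $g$ in $B(z,r)$. Write
$$g_n(z_n+\varrho_nz)=g_n(z_n)+\varrho_n\nabla g_n(z_n)z+\varrho_n^{1+\alpha}g_n^\flat(z).$$
Then $g_n^\flat\to g$ in $\mathcal C^1_{loc}(\R^d)$, and $|\nabla g(z)|\le|z|^\alpha$.

The affine part does not contribute. Indeed, for affine $h$ we have $\tilde h=h$, so $\Xi_h$ is smooth and independent of time. By \eqref{eq:nu}, the variations of $\tilde G^{\xi\xi}$ and $\tilde G^{\xi z}$ are $O(r)$, and those of $\tilde G^{zz}$ and $\mathsf b$ are $O(1)$. By \eqref{eq:V0}, the contribution is locally $O(\varrho_n^{1-\alpha}+\delta_n^{1/2})$ in $L^{N+3}$.

For the remaining part, the variation of $\Xi_h$, rescaled and divided by $\varrho_n^{1+\alpha}$, converges locally smoothly to a vector field $\dot\Xi$. By the last property in \eqref{eq:nu}, its first $\ell$ components are $\tilde g=\int g(z-rz')\theta(z')\,dz'$. The rescaled map $\Xi_0$ tends to the identity. So the limiting variations of $G$ and $\mathsf b$ are $-(D\dot\Xi+D\dot\Xi^T)$ and $(\partial_t-\Delta)\dot\Xi$. The last term of $\Nc_2$ carries a factor $\vartheta$ and disappears. Since $\PP$ is caloric and independent of $z$, we get in $\{\tau>0\}$
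$$\varrho_n^{2-\alpha}(\mathcal Kg_n)^\sharp\to2\,\partial_i\dot\Xi^k\,\partial_{ik}\PP-\big((\partial_t-\Delta)\dot\Xi\big)\cdot\nabla\PP=-(\partial_t-\Delta)(\tilde g\cdot\nabla_\xi\PP).$$

Hence $\psi=\varphi-\partial_{z_j}\tilde g\cdot\nabla_\xi\PP$ is caloric in $\RN\times\{\tau>0\}$, and
$$|\psi|\le C(r+|z|)^{m-1+\alpha}.$$
At infinity, this bound makes $\psi$ a polynomial of parabolic degree at most $m-1$. At the origin, it then forces $\psi=0$.

If instead $\varrho_n$ stays away from $0$, we do not rescale or subtract an affine part. The same computation applies to $g=\lim g_n$, with the cutoff included in $\tilde g$. Now $\psi$ is caloric and vanishes outside $\Omega$, so again $\psi=0$.

In both cases, $|\partial_{z_j}\tilde g\cdot\nabla_\xi\PP|\le Cr^{m-1+\alpha}$. Fix $z$ and dilate $(\xi,\tau)$ parabolically to $0$. We obtain $\partial_jg(z)\cdot\nabla_\xi P_{\hat a}\equiv0$. As $L_{\hat a}=\{\xi=0\}$, the real and imaginary parts of $\partial_jg(z)$ vanish. Thus $\nabla g=0$ and $\varphi=0$.

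Choose $z_n,z_n'$ in the closed unit ball at which the H\"older quotient of $\nabla g_n$ is at least $\|g_n\|/2$. Applying the above with $\varrho_n=|z_n-z_n'|$, we conclude that
\begin{equation}\label{eq:g0}
\|g_n\|\to0.
\end{equation}
By \eqref{eq:VK}, we may from now on absorb $\mathcal Kg_n$ into $f_{2,n}$.

\medskip
\noindent\emph{Step 2: Tangential derivatives.} Along any sequence of boxes,
$$(\partial_t-\Delta)\varphi_n=\partial_{z_j}F_n+F_n',$$
where, locally in $L^{N+3}$, $F_n\to0$ and $F_n'$ is bounded. By interior estimates, $\varphi_n$ is locally the sum of two terms. The first tends to $0$ uniformly, and its gradient tends to $0$ in $L^{N+3}$. The second is bounded in $W^{2,1}_{N+3}$. Since the weak limit $\varphi$ is zero, compactness gives $\varphi_n\to0$ locally uniformly and $\nabla\varphi_n\to0$ locally in $L^{N+3}$. The boxes are arbitrary, so
\begin{equation}\label{eq:z0}
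|\nabla_z\phi_n|_{1+\alpha}+[\nabla\nabla_z\phi_n]_\alpha\to0.
\end{equation}

\medskip
\noindent\emph{Step 3: The modes of degree $m$.} The functions $(\partial_t-\Delta)\phi_n^\sharp$ tend to $0$ locally in $L^{N+3}$, by \eqref{eq:VK} and dominated convergence. So $\phi_n^\sharp$ converges locally in $W^{2,1}_{N+3}$ to a caloric function $\phi_\infty$. By \eqref{eq:z0}, $\phi_\infty$ does not depend on $z$. Since $|\phi_\infty|\le r^m$, it is a parabolically homogeneous polynomial of degree $m$ in $(\xi,\tau)$. It is determined by the constant tensor $\nabla_\xi^m\phi_\infty$, and we claim that this tensor is zero.

For $|z_0|\le2$, write $y=(\bar y,\tilde y)\in\R^\ell\times\R^d$ and
$$\langle f\rangle_{z_0,\tau}=\int f(\sqrt\tau\,\bar y,z_0+\sqrt\tau\,\tilde y,\tau)\rho(y)\,dy,\qquad A_n(z_0,\tau)=\langle\nabla_\xi^m\phi_n\rangle_{z_0,\tau}.$$
After integration by parts, dominated convergence shows that $\varrho_n^{m-2}A_n(z_n,\varrho_n^2)/\mu(\varrho_n)$ tends to $\nabla^m_\xi\phi_\infty$. It is therefore enough to prove that, as $n\to\infty$,
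\begin{equation}\label{eq:goal}
A_n(z_0,\tau)=o\big(\mu(\sqrt\tau)\,\tau^{1-m/2}\big)\quad\text{uniformly in }z_0\text{ and }\tau\le1,
\end{equation}
since $A_n=0$ for $\tau\ge1$. Let $s=-\log(\delta_n^2\tau)$, and let $\mathsf h(y)=(-1)^m\rho^{-1}\nabla_{\bar y}^m\rho$, a tensor of polynomials. Then
\begin{equation}\label{eq:A}
\partial_sA_n=\tau^{1-m/2}\big\langle\mathsf h\,(f_{1,n}+f_{2,n}-\mathcal V\phi_n)\big\rangle_{z_0,\tau}.
\end{equation}
For $f\in Y_2$ and $\tau_1\le1$, we have
\begin{equation}\label{eq:gauss}
\int_{\tau_1/2}^{\tau_1}\langle|\mathsf hf|\rangle_{z_0,\tau}\frac{d\tau}\tau\le C[f]_\alpha\,\mu(\sqrt{\tau_1})\,\tau_1^{\alpha/2}.
\end{equation}
Indeed, covering the region $|y|\le R$ by boxes costs only a power of $R$, and the Gaussian absorbs this factor.

\smallskip
\noindent -- \emph{If $m\ge4$}, the $L^{N+3}$ mean of $\vartheta$ on a box is at most $C\mu(\varrho)^\alpha\le C(\delta_n\varrho)^{2\alpha}$. So $f_{1,n}$ and $\mathcal V\phi_n$ also tend to $0$ in $Y_2$. Here $\mu(\sqrt\tau)\tau^{1-m/2}=\delta_n^{m-2}$. Summing \eqref{eq:gauss} over dyadic intervals in \eqref{eq:A} gives \eqref{eq:goal}.

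\smallskip
\noindent -- \emph{If $m=2$}, then $\mu(\sqrt\tau)=1/s$, and the term $\mathcal V\phi_n$ is of critical size. Take any sequence $(z_n,\tau_n)$ with $\tau_n\le1$, and let $\varrho_n=\sqrt{\tau_n}$. The limit has the form $\phi_\infty=\frac12\xi^TA\xi-\tau\operatorname{tr}A$, and $sA_n\to A$. Since $\nabla_\xi\PP=\xi/(2q)$, at time $\tau_n$ we have
$$s^2\,\mathcal V\phi_n\to\bar y^TA\bar y\quad\text{pointwise in }y.$$
On $\Omega$, $s\mu(r)\le1+\log(1+|\bar y|^2)$. So $s^2\mu\vartheta\le s^2\mu^2(1+|\bar y|^2)$ is bounded by a fixed polynomial in $y$, and dominated convergence applies. As $\langle\mathsf h\,\bar y^TA\bar y\rangle=2A$ and the sequence is arbitrary, we obtain
$$s^2\langle\mathsf h\,\mathcal V\phi_n\rangle_{z_0,\tau}=2sA_n+o(1),\qquad s^2\langle\mathsf hf_{1,n}\rangle_{z_0,\tau}=o(1),$$
uniformly in $z_0$ and $\tau\le1$. Equation \eqref{eq:A} becomes
$$\partial_s(s^2A_n)=o(1)+s^2\langle\mathsf hf_{2,n}\rangle_{z_0,\tau}.$$
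Integrate from $\tau=1$, where $A_n=0$, and use \eqref{eq:gauss} for the last term. We get $s^2A_n=o(s)$, which is \eqref{eq:goal}.

\medskip
Thus $\phi_n^\sharp\to0$ locally in $W^{2,1}_{N+3}$ along every sequence of boxes. Hence
$$|\phi_n|_2+|\nabla\phi_n|_1+[\nabla^2\phi_n]_0\to0.$$
With \eqref{eq:g0} and \eqref{eq:z0}, this contradicts $\|\phi_n\|_X+\|g_n\|=1$. Proposition \ref{pr:lin} is proved.\hfill$\square$

\end{document}
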